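\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{innernamed}{Theorem}
\newenvironment{ctheorem}[1]{\renewcommand\theinnernamed{#1}\innernamed}{\endinnernamed}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\mZ}{\mathscr{Z}}
\newcommand{\mC}{\mathscr{C}}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\capa}{\operatorname{cap}}

\title[Weak bonds and the zeros of the Lyapunov exponent]{Weak bonds and the Hausdorff dimension of the zeros of the Lyapunov exponent}
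\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $\mZ$ denote the set of energies at which the Lyapunov exponent of an ergodic Jacobi matrix vanishes. We prove that if the off-diagonal entries are at most $t$ in modulus with probability at least $ct^\gamma$, then $\mZ$ has finite Hausdorff measure in dimension $\gamma/(1+\gamma)$. The dynamics is arbitrary, and the exponent is optimal for every $\gamma$. The same bound holds for unbounded potentials. In particular, on the bicritical line of the extended Harper model the spectrum has Hausdorff dimension at most $1/3$ at every irrational frequency.

\smallskip
\noindent\textbf{Keywords}. Singular Jacobi matrices, Lyapunov exponent, Hausdorff dimension, Thouless formula, extended Harper model.

\smallskip
\noindent\textbf{2020MSC}. 47B36, 28A78, 82B44.
\end{abstract}

\maketitle

\section{Introduction}

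Dombrowski \cite{Dom1978} showed in 1978 that arbitrarily small off-diagonal entries destroy the absolutely continuous spectrum of a Jacobi matrix. Simon and Spencer \cite{SS1989} later proved the same for arbitrarily large diagonal entries. We are concerned with the ergodic form of these results.

Let $T$ be an invertible ergodic measure-preserving transformation of a probability space $(\Omega,\bP)$. Given measurable $v:\Omega\to\bR$ and $b:\Omega\to\bC$, put $v_n=v(T^n\omega)$, $b_n=b(T^n\omega)$ and
$$(J_\omega\psi)(n):=b_n\psi(n+1)+\overline{b_{n-1}}\,\psi(n-1)+v_n\psi(n),\qquad \psi\in\ell^2(\bZ).$$
We always assume that one of the following holds:
\begin{itemize}
\item[(J)] $v$ and $b$ are bounded, and $\log|b|$ is integrable;
\item[(S)] $b\equiv1$, and $\log(1+|v|)$ is integrable.
\end{itemize}
Let $L$ be the Lyapunov exponent, and write
$$\mZ:=\{E\in\bR:L(E)=0\},\qquad
r(t):=\begin{cases}\bP(|b|\le t)&\text{in case (J)},\\ \bP(|v|\ge 1/t)&\text{in case (S)}.\end{cases}$$
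Combined with Kotani theory (see \cite{Sim1983}, and \cite{BHJ2019} for singular Jacobi matrices), the two results above take the following form.

\begin{ctheorem}{DSS}\label{th:DSS}
If $r(t)>0$ for every $t>0$, then $\mZ$ has Lebesgue measure zero.
\end{ctheorem}

\noindent This leaves open how large $\mZ$ can be in the sense of dimension. The question matters most for critical operators, whose whole spectrum is $\mZ$. For the critical almost Mathieu operator, a conjecture often attributed to Thouless put the dimension at $1/2$. Last \cite{Las1994} obtained the upper bound for a set of frequencies of measure zero, and the following theorem is due to Becker, Jitomirskaya and Krasovsky \cite{BJK1}.

\begin{ctheorem}{BJK}\label{th:BJK}
At every irrational frequency, the spectrum of the critical almost Mathieu operator has Hausdorff dimension at most $1/2$.
\end{ctheorem}

\noindent Their proof first converts the operator into the Jacobi matrix with $v=0$ and $b(\theta)=2\sin2\pi\theta$. It then cuts this matrix at its weak bonds and estimates the resulting errors in trace norm. Two special features are used: the return times of a circle rotation, and a commutator identity which makes the blocks at different phases nearly isospectral. The same authors treat graphene in \cite{BJK1} and extended Harper operators in \cite{BJK2}.

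We show that neither feature is needed, and we find the optimal bound for the dimension of $\mZ$ in terms of the frequency of weak bonds. To our knowledge, no bound below $1$ was known for general ergodic families. We write $|\cdot|$ for Lebesgue measure and $\cH^d$ for $d$-dimensional Hausdorff measure.

\begin{theorem}\label{th:main}
Assume \textup{(J)} or \textup{(S)}. If $\gamma>0$ and
\begin{equation}\label{eq:tail}
\limsup_{t\downarrow0}\,t^{-\gamma}r(t)>0,
\end{equation}
then $\cH^{\gamma/(1+\gamma)}(\mZ)<\infty$, and hence
\begin{equation}\label{eq:dim}
\dimH\mZ\le\frac{\gamma}{1+\gamma}.
\end{equation}
Also, there is an absolute constant $C$ such that in case \textup{(J)}, for every $t>0$,
\begin{equation}\label{eq:level}
\big|\{E\in\bR: L(E)<r(t)/2\}\big|\le Ct.
\end{equation}
\end{theorem}

\begin{theorem}\label{th:sharp}
For every $\gamma>0$ there is an ergodic family satisfying \textup{(J)} and \eqref{eq:tail} for which equality holds in \eqref{eq:dim}.
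\end{theorem}

For quasiperiodic operators we obtain the following.

\begin{corollary}\label{coro:qp}
Let $T$ be the rotation of $\bR/\bZ$ by an irrational $\alpha$, and let $k>0$.
\begin{enumerate}
\item In case \textup{(J)}, if $|b(\theta)|\le C|\theta-\theta_0|^k$ near some $\theta_0$, then $\cH^{1/(k+1)}(\mZ)<\infty$.
\item In case \textup{(S)}, if $|v(\theta)|\ge c|\theta-\theta_0|^{-k}$ near some $\theta_0$, where $c>0$, then $\cH^{1/(k+1)}(\mZ)<\infty$.
\item In case \textup{(J)}, if $v$ is continuous, $b$ is Lipschitz, and $b(\theta_0)=b(\theta_0+m\alpha)=0$ for some $\theta_0$ and some integer $m\ge1$, then $\dimH\mZ\le1/3$.
\end{enumerate}
\end{corollary}

\noindent The Lyapunov exponent of the Jacobi matrix with $v=0$ and $b=2\sin2\pi\theta$ vanishes on its spectrum \cite[Section 4]{BJK1}. So, given the conversion mentioned above, Theorem \ref{th:BJK} is a special case of part (1) with $k=1$.

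The extended Harper model describes an electron on the square lattice in a magnetic field, with hopping to nearest and next-nearest neighbors. When the two diagonal hoppings are equal, it is given by
\begin{equation}\label{eq:EHM}
v(\theta)=2\cos2\pi\theta,\qquad b(\theta)=\lambda_2+2\lambda_1\cos2\pi(\theta+\alpha/2).
\end{equation}
For irrational $\alpha$ its spectrum $\Sigma(\lambda_1,\lambda_2)$ does not depend on $\theta$. Consider the region
$$\mC:=\{(\lambda_1,\lambda_2):\lambda_2>0,\ 2\lambda_1\ge\max(1,\lambda_2)\}$$
where the diagonal hopping dominates. The part of $\mC$ on which $2\lambda_1=\max(1,\lambda_2)$ is the \textit{bicritical line} of Han, Thouless, Hiramoto and Kohmoto \cite{HTHK1994}. They found numerically that the spectrum scales differently there than it does for the critical almost Mathieu operator. We obtain a bound smaller than the one in Theorem \ref{th:BJK}, both on this line and generically in $\mC$.

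\begin{corollary}\label{coro:EHM}
Let $\alpha$ be irrational. On the bicritical line, $\cH^{1/3}(\Sigma(\lambda_1,\lambda_2))<\infty$. Further,
\begin{equation}\label{eq:third}
\dimH\Sigma(\lambda_1,\lambda_2)\le\frac13
\end{equation}
for $(\lambda_1,\lambda_2)$ in a dense $G_\delta$ subset of $\mC$. This subset contains every point of $\mC$ with $\lambda_2=2\lambda_1|\cos\pi m\alpha|$ for some integer $m$.
\end{corollary}

The proof of Theorem \ref{th:main} strengthens the weak bonds instead of cutting them. If each bond of size at most $t$ is multiplied by $e$, then the constant term in the Thouless formula drops by $r(t)$, while the operator changes by only $O(t\,r(t))$ in trace norm per site. The new Lyapunov exponent is still nonnegative. Hence the old one is at least $r(t)/2$ outside a small set of energies.

Section \ref{sec:thouless} collects the standard facts that we use, and Section \ref{sec:lower} turns the above observation into three lower bounds for $L$. Section \ref{sec:cover} converts such bounds into covers of $\mZ$. Theorems \ref{th:main} and \ref{th:sharp} are proved in Sections \ref{sec:main} and \ref{sec:sharp}, and the corollaries in Section \ref{sec:coro}. Section \ref{sec:conclusion} records what remains open.

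\section{The Thouless formula and a comparison inequality}\label{sec:thouless}

\subsection{Standard facts}

After conjugating by a diagonal unitary matrix, we may replace $b$ by $|b|$. Thus we assume that $b>0$ almost surely. For $z\in\bC$, the Lyapunov exponent is
$$L(z):=\lim_{n\to\infty}\frac1n\bE\log\|A_n\cdots A_1\|,\qquad
A_k:=\frac1{b_k}\begin{pmatrix}z-v_k&-b_{k-1}\\ b_k&0\end{pmatrix}.$$
It is nonnegative because $\det(A_n\cdots A_1)=b_0/b_n$. Let $\nu$ be the density of states, a probability measure supported on the almost sure spectrum. The Thouless formula (see \cite{CS1983}, \cite[Chapter 5]{Tes2000} and \cite[Section 2.2]{BJK1}) states that
\begin{equation}\label{eq:thouless}
L(z)=\int\log|z-x|\,d\nu(x)-\bE\log b\qquad(z\in\bC).
\end{equation}
In particular, $L$ is harmonic in the upper half-plane $\bC_+$.

Let $J^{(n)}$ be the restriction of $J_\omega$ to the sites $1,\ldots,n$. Then
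\begin{equation}\label{eq:det}
L(z)=\lim_{n\to\infty}\frac1n\bE\log\big|\det(J^{(n)}-z)\big|-\bE\log b\qquad(z\in\bC_+).
\end{equation}
Indeed, the upper left entry of $b_1\cdots b_nA_n\cdots A_1$ is $\det(z-J^{(n)})$. The other entries are bounded multiples of the same determinant with the first site, the last site, or both removed. Each removal multiplies the determinant by a diagonal entry of a resolvent, which has modulus at most $1/\im z$.

For a finite real measure $\sigma$ on $\bR$, with total variation $\|\sigma\|$, we write
$$R_\sigma(z):=\re\int\frac{d\sigma(x)}{x-z}\qquad(z\in\bC_+).$$
On a horizontal line, $R_\sigma$ is a constant multiple of the Hilbert transform of the Poisson integral of $\sigma$. The latter has $L^1$ norm at most $\|\sigma\|$. Kolmogorov's weak type inequality therefore gives an absolute constant $C_0$ such that
\begin{equation}\label{eq:weak}
\big|\{x\in\bR:|R_\sigma(x+i\varepsilon)|\ge u\}\big|\le\frac{C_0\|\sigma\|}{u}\qquad(\varepsilon,u>0).
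\end{equation}

\subsection{A comparison inequality}

Let $J_s$, $0\le s\le1$, be ergodic families over $(\Omega,\bP,T)$ with coefficients $v^s$ and $b^s$, where $J_0=J$. In each application, $J_s$ is obtained by multiplying $b$ by $e^s$, or $v$ by $e^{-s}$, on a fixed subset of $\Omega$. A dot denotes the derivative in $s$.

Let $\psi_1,\ldots,\psi_n$ be a real orthonormal eigenbasis of $J_s^{(n)}$, with eigenvalues $x_1,\ldots,x_n$. We define
\begin{equation}\label{eq:sigma}
\sigma_n:=-\frac1n\,\bE\int_0^1\sum_{j=1}^n\big\langle\psi_j,\dot J^{(n)}_s\psi_j\big\rangle\,\delta_{x_j}\,ds.
\end{equation}
The inner sum does not depend on the basis, since it integrates a function $f$ to $\operatorname{tr}\big(\dot J_s^{(n)}f(J_s^{(n)})\big)$. We use $\sigma_n$ in case (J), where it is a finite measure.

\begin{lemma}\label{le:compare}
For $z\in\bC_+$,
\begin{equation}\label{eq:compare}
L(z)\ge\bE\log\frac{b^1}{b}-\lim_{n\to\infty}\frac1n\,\bE\int_0^1\re\operatorname{tr}\Big(\dot J^{(n)}_s\big(J_s^{(n)}-z\big)^{-1}\Big)\,ds.
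\end{equation}
In case \textup{(J)}, the right-hand side equals $\bE\log(b^1/b)+\lim_nR_{\sigma_n}(z)$.
\end{lemma}

\begin{proof}
The integrand is the derivative of $\log|\det(J_s^{(n)}-z)|$. By \eqref{eq:det}, the limit exists and the right-hand side of \eqref{eq:compare} equals $L(z)-L_1(z)$, where $L_1$ is the Lyapunov exponent of $J_1$. Since $L_1\ge0$, the inequality follows. The last assertion is immediate from \eqref{eq:sigma}.
\end{proof}

We will use two more facts without comment. First, $\sum_j|\psi_j(k)\psi_j(l)|\le1$ for all sites $k$ and $l$. Second, a sequence of measures of bounded total variation has a weak-$*$ convergent subsequence. Along it the transforms $R$ converge pointwise in $\bC_+$, and the total variation does not increase in the limit.

\section{Three lower bounds}\label{sec:lower}

\subsection{A weak bond}

\begin{lemma}\label{le:bond}
Assume \textup{(J)}. For every $t>0$ there is a real measure $\sigma$ such that
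$$\|\sigma\|\le6t\,r(t)\qquad\text{and}\qquad L(z)\ge r(t)+R_\sigma(z)\quad(z\in\bC_+).$$
\end{lemma}

\begin{proof}
Let $A:=\{b\le t\}$, and multiply $b$ by $e^s$ on $A$. Then $\bE\log(b^1/b)=\bP(A)=r(t)$, and
\begin{equation}\label{eq:velocity}
\big\langle\psi_j,\dot J^{(n)}_s\psi_j\big\rangle=2e^s\sum_{\substack{1\le k<n\\ T^k\omega\in A}}b_k\,\psi_j(k)\psi_j(k+1).
\end{equation}
When we take absolute values and sum over $j$, each $k$ contributes at most $2et<6t$. The expected number of such $k$ is at most $n\,r(t)$. Hence $\|\sigma_n\|\le6t\,r(t)$. By Lemma \ref{le:compare}, any weak-$*$ limit point of $(\sigma_n)$ has the required properties.
\end{proof}

\subsection{A high barrier}

\begin{lemma}\label{le:barrier}
Assume \textup{(S)}. For every $0<t\le1/24$ there is a real measure $\sigma$ such that
$$\|\sigma\|\le24t\,r(t)\qquad\text{and}\qquad L(z)\ge\frac{r(t)}2+R_\sigma(z)\quad\Big(z\in\bC_+,\ |z|\le\frac1{12t}\Big).$$
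\end{lemma}

\begin{proof}
Let $A:=\{|v|\ge1/t\}$, and multiply $v$ by $e^{-s}$ on $A$. Let $\mu_k:=\sum_j\psi_j(k)^2\delta_{x_j}$ be the spectral measure of $J_s^{(n)}$ at the site $k$. Then \eqref{eq:compare} reads
\begin{equation}\label{eq:barrier}
L(z)\ge\lim_{n\to\infty}\frac1n\,\bE\int_0^1\sum_{\substack{1\le k\le n\\ T^k\omega\in A}}\re\int\frac{v^s_k\,d\mu_k(x)}{x-z}\,ds.
\end{equation}

Fix $k$ in this sum and put $V:=v_k^s$, so that $|V|\ge1/(3t)\ge8$ and $|z|\le|V|/4$. If $e_k$ is the $k$th unit vector, then
$$\int(x-V)^2\,d\mu_k(x)=\big\|(J^{(n)}_s-V)e_k\big\|^2\le2.$$
Let $\mu_k'$ be the restriction of $\mu_k$ to $\{|x-V|>|V|/2\}$. Chebyshev's inequality gives $\|\mu_k'\|\le8/V^2\le1/8$, and also $\|V\mu_k'\|\le24t$.

For $|x-V|\le|V|/2$, the number $w:=(x-z)/V$ satisfies $|w-1|\le3/4$, and so $\re(1/w)\ge4/7$. These $x$ have $\mu_k$-measure at least $7/8$. Therefore,
$$\re\int\frac{V\,d\mu_k(x)}{x-z}\ge\frac12+R_{V\mu_k'}(z).$$
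We insert this in \eqref{eq:barrier}. The measures $\frac1n\bE\int_0^1\sum_kv_k^s\mu'_k\,ds$ do not depend on $z$, and have total variation at most $24t\,r(t)$. We take $\sigma$ to be one of their weak-$*$ limit points.
\end{proof}

\subsection{Two weak bonds}

Under the hypotheses of Corollary \ref{coro:qp}(3), the sites $1,\ldots,m$ split off from $J_{\theta_0}$. We denote the resulting $m\times m$ block by $B$.

\begin{lemma}\label{le:two}
Assume the hypotheses of Corollary \ref{coro:qp}\textup{(3)}. Let $I$ be a compact interval at distance $3\delta>0$ from the spectrum of $B$. There is a constant $K$ such that for every sufficiently small $r>0$, some real measure $\sigma$ satisfies
$$\|\sigma\|\le Kr^3\qquad\text{and}\qquad L(z)\ge\frac r2+R_\sigma(z)\quad\big(z\in\bC_+,\ \operatorname{dist}(z,I)<\delta/2\big).$$
\end{lemma}

\begin{proof}
Let $A$ be the arc of length $r$ centered at $\theta_0$, and multiply $b$ by $e^s$ on $A$. Then $\bE\log(b^1/b)=r$, and \eqref{eq:velocity} holds. Below, $C$ denotes constants that depend only on the Lipschitz constant of $b$.

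Suppose that $T^k\omega\in A$, and let $B_k$ be the block of $J_s$ on the sites $k+1,\ldots,k+m$. If $r$ is small, then $T^jA\cap A=\emptyset$ for $1\le j\le m$, and $\|B_k-B\|\le\delta$ by continuity. We also have $b_k\le Cr$ and $b_{k+m}\le Cr$.

Write $\sigma_n=\sigma_n'+\sigma_n''$, where $\sigma_n'$ is the restriction of $\sigma_n$ to the $\delta$-neighborhood of $I$. If $x_j$ lies in this neighborhood, then $\|(B_k-x_j)^{-1}\|\le1/\delta$. For $k+m<n$, the eigenvalue equation on the block is
$$(B_k-x_j)\,\psi_j\big|_{[k+1,k+m]}=-e^sb_k\psi_j(k)\,e_{k+1}-b_{k+m}\psi_j(k+m+1)\,e_{k+m}.$$
It follows that
$$|\psi_j(k+1)|\le\frac{Cr}{\delta}\big(|\psi_j(k)|+|\psi_j(k+m+1)|\big).$$
We substitute this into \eqref{eq:velocity} and sum over these $j$. At most $m$ indices $k$ have $k+m\ge n$, and so
$$\|\sigma_n'\|\le Cr^3/\delta+O(1/n).$$
On the other hand, $\|\sigma_n''\|\le Cr^2$ as in Lemma \ref{le:bond}. If $\operatorname{dist}(z,I)<\delta/2$ and $r$ is small, then $|R_{\sigma_n''}(z)|\le2Cr^2/\delta\le r/2$. The result now follows from Lemma \ref{le:compare}, with $\sigma$ a weak-$*$ limit point of $(\sigma_n')$.
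\end{proof}

\section{A covering lemma}\label{sec:cover}

We now pass from lower bounds on $L$ to covers of $\mZ$. The idea of doing so through the Thouless formula appears in the work of Last and Shamis \cite{LS2016} and of Avila, Last, Shamis and Zhou \cite{ALSZ2024} on the almost Mathieu operator at Liouville frequencies.

\begin{lemma}\label{le:cover}
Let $\gamma,K>0$ and $d:=\gamma/(1+\gamma)$. Let $I$ be a compact interval and let $U$ be a neighborhood of $I$ in $\bC$. Suppose that there are arbitrarily small $r>0$ for which some real measure $\sigma$ satisfies
\begin{equation}\label{eq:hyp}
\|\sigma\|\le Kr^{1+1/\gamma}\qquad\text{and}\qquad L\ge\frac r2+R_\sigma\quad\text{on }U\cap\bC_+.
\end{equation}
Then $\cH^d(\mZ\cap I)$ is bounded by a constant that depends only on $\gamma$ and $K$.
\end{lemma}

\begin{proof}
Write $\nu(E,\rho):=\nu([E-\rho,E+\rho])$, and define
\begin{align*}
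Y&:=\{E\in\bR:\nu(E,\rho)>\rho^d\text{ for arbitrarily small }\rho>0\},\\
Z_N&:=\{E\in\mZ\cap I:\nu(E,\rho)\le\rho^d\text{ for all }0<\rho\le1/N\}.
\end{align*}
The sets $Z_N$ increase with $N$, and their union is $(\mZ\cap I)\setminus Y$.

Given $\eta>0$, the Vitali covering lemma provides disjoint intervals $[E_i-\rho_i,E_i+\rho_i]$, with $\rho_i<\eta$ and $\nu(E_i,\rho_i)>\rho_i^d$, whose fivefold enlargements cover $Y$. Since $\sum_i\rho_i^d\le1$, we obtain
\begin{equation}\label{eq:Y}
\cH^d(Y)\le10^d.
\end{equation}

Next, let $E\in Z_N$. Since $L(E)=0$, formula \eqref{eq:thouless} gives
\begin{align*}
L(E+i\varepsilon)&=\frac12\int\log\Big(1+\frac{\varepsilon^2}{(x-E)^2}\Big)\,d\nu(x)
=\int_0^\infty\frac{\varepsilon^2\,\nu(E,\rho)}{\rho(\rho^2+\varepsilon^2)}\,d\rho\\
&\le C_d\,\varepsilon^d+\frac{N^2\varepsilon^2}{2},
\qquad\text{where}\quad C_d:=\int_0^\infty\frac{u^{d-1}}{1+u^2}\,du.
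\end{align*}
This is at most $2C_d\varepsilon^d$ once $\varepsilon$ is small in terms of $N$ and $d$. Since $L$ is nonnegative and harmonic in the disc of radius $\varepsilon$ about $E+i\varepsilon$, Harnack's inequality yields
\begin{equation}\label{eq:harnack}
L(x+i\varepsilon)\le6C_d\,\varepsilon^d\qquad\text{whenever }\operatorname{dist}(x,Z_N)<\varepsilon/2.
\end{equation}

Now take a small $r$ for which \eqref{eq:hyp} holds, and define $\varepsilon$ by $6C_d\varepsilon^d=r/4$. The points $x+i\varepsilon$ in \eqref{eq:harnack} then lie in $U$, and so they satisfy $R_\sigma(x+i\varepsilon)\le-r/4$. By \eqref{eq:weak} and the identity $d/\gamma=1-d$,
$$\big|\{x:\operatorname{dist}(x,Z_N)<\varepsilon/2\}\big|\le4C_0Kr^{1/\gamma}=K'\varepsilon^{1-d},$$
where $K':=4C_0K(24C_d)^{1/\gamma}$. Hence a maximal $\varepsilon$-separated subset of $Z_N$ has at most $K'\varepsilon^{-d}$ points. The intervals of length $2\varepsilon$ centered at these points cover $Z_N$. Letting $r\to0$, we find that
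\begin{equation}\label{eq:ZN}
\cH^d(Z_N)\le2^dK'.
\end{equation}
This bound does not depend on $N$, and Hausdorff outer measure is continuous along increasing unions. Thus \eqref{eq:Y} and \eqref{eq:ZN} give $\cH^d(\mZ\cap I)\le10^d+2^dK'$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

By \eqref{eq:tail}, there are $c>0$ and $t_j\downarrow0$ such that $r_j:=r(t_j)\ge ct_j^\gamma$. Also $r_j\to0$, because $b$ is almost surely nonzero and $v$ is finite.

Fix a compact interval $I$ and a bounded neighborhood $U$ of it. We apply Lemma \ref{le:bond} in case (J), and Lemma \ref{le:barrier} in case (S). For all large $j$ we obtain a measure $\sigma$ such that $L\ge r_j/2+R_\sigma$ on $U\cap\bC_+$ and
$$\|\sigma\|\le24t_jr_j\le24c^{-1/\gamma}r_j^{1+1/\gamma}.$$
Lemma \ref{le:cover} now bounds $\cH^{\gamma/(1+\gamma)}(\mZ\cap I)$ independently of $I$. Letting $I$ increase to $\bR$ proves the first assertion.

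For \eqref{eq:level}, we may assume that $r(t)>0$. By Lemma \ref{le:bond} and \eqref{eq:weak},
$$\big|\{x:L(x+i\varepsilon)<r(t)/2\}\big|\le12C_0t\qquad(\varepsilon>0).$$
By \eqref{eq:thouless}, $L(x+i\varepsilon)$ decreases to $L(x)$ as $\varepsilon\downarrow0$. So these sets increase to the set in \eqref{eq:level}, and the proof is complete.\qed

\section{Proof of Theorem \ref{th:sharp}}\label{sec:sharp}

Our example comes from orthogonal polynomials on a Cantor set defined by composing polynomials. Such Jacobi matrices go back to Bellissard, Bessis and Moussa \cite{BBM1982}; see \cite{AG2017} for compositions of varying polynomials. We prove the properties that we need.

\subsection{A Cantor set}

Let $I:=[-1,1]$. For $j\ge1$, put $D_j:=j+7$ and $\Lambda_j:=2D_j^{1/\gamma}$. Let $f_j$ be the polynomial of degree $D_j$ given by
$$f_j(\cos\phi)=\Lambda_j\cos D_j\phi.$$
Since $\Lambda_j\ge2$, the complex preimage $f_j^{-1}(I)$ consists of $D_j$ disjoint subintervals of $I$, each mapped bijectively onto $I$. On these intervals $|\cos D_j\phi|\le1/2$, and so
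\begin{equation}\label{eq:fprime}
|f_j'(\cos\phi)|=\Lambda_jD_j\frac{|\sin D_j\phi|}{|\sin\phi|}\ge\frac{\Lambda_jD_j}{2}=D_j^{1+1/\gamma}.
\end{equation}
We define
$$F_k:=f_k\circ\cdots\circ f_1,\qquad n_k:=D_1\cdots D_k,\qquad X:=\bigcap_{k\ge1}F_k^{-1}(I).$$
The leading coefficient $\ell_k$ of $F_k$ satisfies
$$\frac{\log\ell_k}{n_k}=\sum_{j=1}^k\frac{\log(2^{D_j-1}\Lambda_j)}{n_j},$$
and this sum converges as $k\to\infty$. The logarithmic capacity of $F_k^{-1}(I)$ is $(2\ell_k)^{-1/n_k}$, and capacity is continuous along decreasing sequences of compact sets \cite[Chapter 5]{Ran1995}. Therefore,
\begin{equation}\label{eq:cap}
\log\capa X=-\lim_{k\to\infty}\frac{\log\ell_k}{n_k}>-\infty.
\end{equation}

\begin{lemma}\label{le:dimX}
We have $\dimH X\ge\gamma/(1+\gamma)$.
\end{lemma}

\begin{proof}
Call a component of $f_j^{-1}(I)$ \textit{central} if it corresponds to an interval of $\phi$ inside $[\pi/4,3\pi/4]$. In the variable $\phi$, the components have centers $\pi/D_j$ apart and lengths at most $\pi/(3D_j)$. Hence there are at least $D_j/4$ central components, and their mutual distances in $I$ are at least $1/D_j$. On each of them, $|f_j'|\le\sqrt2\Lambda_jD_j\le4D_j^{1+1/\gamma}$.

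A point $x\in X$ is determined by its digits, the $j$th digit being the component of $f_j^{-1}(I)$ that contains $F_{j-1}(x)$. Here $F_0$ is the identity and $n_0=1$. Let $X'$ be the set of points all of whose digits are central. Give $X'$ the probability measure under which the digits are independent and uniform.

If two points of $X'$ first differ in the $k$th digit, then the mean value theorem for $F_{k-1}$ shows that their distance is at least
$$\delta_k:=D_k^{-1}\,4^{-k}\,n_{k-1}^{-1-1/\gamma}.$$
The sequence $(\delta_k)$ is decreasing. So the points of $X'$ in a set of diameter between $\delta_{k+1}$ and $\delta_k$, the latter excluded, share their first $k$ digits. Such a set has measure at most $4^k/n_k$. Since $\log n_k\sim k\log k$,
$$\lim_{k\to\infty}\frac{\log(4^k/n_k)}{\log\delta_{k+1}}=\frac{1}{1+1/\gamma}.$$
The lemma follows from the mass distribution principle.
\end{proof}

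\subsection{Its Jacobi matrix}

Let $\mu$ be the probability measure on $X$ under which the digits are independent and uniform among all components. Let $\mu_k$ be its image under $F_k$. Then
\begin{equation}\label{eq:pull}
\int g\,d\mu=\int\frac1{n_k}\sum_{F_k(x)=y}g(x)\,d\mu_k(y).
\end{equation}
For a probability measure $\tau$ on $I$ with infinite support, let $h_m(\tau)$ be the least $L^2(\tau)$ norm of a monic real polynomial of degree $m$. Multiplication by $x$ shows that $h_m(\tau)\le h_{m-1}(\tau)$.

Let $J_+$ be the half-line Jacobi matrix of $\mu$. Its spectrum is $X$, its diagonal entries lie in $I$, and its off-diagonal entries are
$$\beta_m=\frac{h_m(\mu)}{h_{m-1}(\mu)}\in(0,1]\qquad(m\ge1).$$

\begin{lemma}\label{le:beta}
For all $k,m\ge1$,
\begin{equation}\label{eq:beta}
\beta_{mn_k}\le n_k^{-1/\gamma}\qquad\text{and}\qquad\beta_1\beta_2\cdots\beta_{n_k-1}\ge\ell_k^{-1}.
\end{equation}
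\end{lemma}

\begin{proof}
If $Q$ is monic of degree $m$, then $\ell_k^{-m}Q\circ F_k$ is monic of degree $mn_k$. Hence
\begin{equation}\label{eq:hup}
h_{mn_k}(\mu)\le\ell_k^{-m}h_m(\mu_k).
\end{equation}
Next, let $P$ be monic of degree $mn_k-1$, and for $y\in I$ put
$$S(y):=\sum_{F_k(x)=y}\frac{P(x)}{F_k'(x)}=\frac1{2\pi i}\oint\frac{P(x)\,dx}{F_k(x)-y},$$
where the integral is over a large circle. Expanding the integrand in powers of $y$, we see that $S$ is a polynomial of degree $m-1$ with leading coefficient $\ell_k^{-m}$. By \eqref{eq:fprime}, $|F_k'|\ge n_k^{1+1/\gamma}$ on $F_k^{-1}(I)$. The Cauchy--Schwarz inequality then gives
$$S(y)^2\le n_k^{-2/\gamma}\cdot\frac1{n_k}\sum_{F_k(x)=y}P(x)^2.$$
We integrate this by means of \eqref{eq:pull} and minimize over $P$, to get
\begin{equation}\label{eq:hdown}
\ell_k^{-m}h_{m-1}(\mu_k)\le n_k^{-1/\gamma}h_{mn_k-1}(\mu).
\end{equation}
The first inequality in \eqref{eq:beta} follows from \eqref{eq:hup} and \eqref{eq:hdown}. The second follows from \eqref{eq:hdown} with $m=1$.
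\end{proof}

\subsection{An ergodic family}

Extend the entries of $J_+$ by zeros to a point of $(I\times[0,1])^{\bZ}$. Let $T$ be the shift, and let $\Omega$ be the set of limit points of the forward orbit of this point. Let $v$ and $b$ be the two coordinates at the origin.

For every $\omega\in\Omega$, the spectrum of $J_\omega$ lies in $X$. Indeed, a finitely supported approximate eigenvector of $J_\omega$ can be translated to one of $J_+$. Also, by Lemma \ref{le:beta}, any $n_k$ consecutive off-diagonal entries of $J_\omega$ include one that is at most $n_k^{-1/\gamma}$. So every invariant probability measure $\bP$ on $\Omega$ satisfies
$$\bP\big(b\le n_k^{-1/\gamma}\big)\ge1/n_k,$$
which gives \eqref{eq:tail}.

Take a weak limit point of the uniform measures on the first $n_k-1$ shifts of $J_+$. It is an invariant measure on $\Omega$. The function $\log b$ is upper semicontinuous and bounded above, so its integral against this measure is at least $\log\capa X$, by \eqref{eq:cap} and \eqref{eq:beta}. Hence some ergodic component $\bP$ satisfies
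$$\bE\log b\ge\log\capa X.$$
In particular, (J) holds for $\bP$.

The density of states $\nu$ of this family is supported on $X$. Integrating \eqref{eq:thouless} against $\nu$, and using the definition of capacity, we get
$$0\le\int L\,d\nu=\iint\log|x-y|\,d\nu(x)\,d\nu(y)-\bE\log b\le\log\capa X-\bE\log b\le0.$$
Thus $\nu$ is the equilibrium measure of $X$, and $\bE\log b=\log\capa X$. By Frostman's theorem \cite[Chapter 3]{Ran1995}, the potential of $\nu$ equals $\log\capa X$ on $X$ outside a polar set. That is, $X\setminus\mZ$ is polar, and so it has Hausdorff dimension zero. Lemma \ref{le:dimX} now gives $\dimH\mZ\ge\gamma/(1+\gamma)$. The reverse inequality is \eqref{eq:dim}.\qed

\section{Proofs of the corollaries}\label{sec:coro}

\begin{proof}[Proof of Corollary \ref{coro:qp}]
In parts (1) and (2), we have $r(t)\ge c't^{1/k}$ for small $t$ and some $c'>0$. So Theorem \ref{th:main} applies with $\gamma=1/k$.

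In part (3), Lemma \ref{le:two} verifies \eqref{eq:hyp} with $\gamma=1/2$ for every compact interval $I$ that avoids the spectrum of $B$. Hence $\cH^{1/3}(\mZ\cap I)<\infty$ by Lemma \ref{le:cover}. Countably many such intervals cover all but finitely many points of $\bR$.
\end{proof}

For the model \eqref{eq:EHM} we quote two known facts, both valid for every irrational $\alpha$; see \cite{JM2012} and \cite[Section 1]{AJM2017}. First, Jitomirskaya and Marx proved that $L$ vanishes on the spectrum when $(\lambda_1,\lambda_2)\in\mC$, which is part of their region III. Thus
\begin{equation}\label{eq:JM}
\Sigma(\lambda_1,\lambda_2)\subset\mZ.
\end{equation}
Second, Aubry duality gives
\begin{equation}\label{eq:dual}
\Sigma(\lambda_1,\lambda_2)=\lambda_2\,\Sigma(\lambda_1/\lambda_2,1/\lambda_2).
\end{equation}

\begin{proof}[Proof of Corollary \ref{coro:EHM}]
Condition (J) holds because $b$ is a nonzero trigonometric polynomial. If $2\lambda_1=\lambda_2\ge1$, then
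$$b(\theta)=2\lambda_2\cos^2\pi(\theta+\alpha/2)$$
has a double zero. So $\cH^{1/3}(\Sigma)<\infty$ by \eqref{eq:JM} and Corollary \ref{coro:qp}(1). The rest of the bicritical line is $2\lambda_1=1>\lambda_2$, and \eqref{eq:dual} reduces it to the previous case.

Now let $(\lambda_1,\lambda_2)\in\mC$ satisfy $\lambda_2=2\lambda_1|\cos\pi m\alpha|$. The case $m=0$ has just been treated, so we may take $m\ge1$. Choose $y\in\{m\alpha/2,\,(m\alpha+1)/2\}$ with $\cos2\pi y=-|\cos\pi m\alpha|$. Then $b$ vanishes at the two points $-\alpha/2\pm y$, whose difference is $m\alpha$ modulo $1$. Hence \eqref{eq:third} follows from \eqref{eq:JM} and Corollary \ref{coro:qp}(3). Since $\alpha$ is irrational, these couplings are dense in $\mC$.

It remains to see that \eqref{eq:third} defines a $G_\delta$ set. Let $O_N$ be the set of couplings in $\mC$ for which $\Sigma$ has a finite cover by open intervals $I_i$ with
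$$\sum_i|I_i|^{1/3+1/N}<1/N.$$
The operator depends continuously in norm on the couplings, so $O_N$ is open in $\mC$. Since $\Sigma$ is compact, \eqref{eq:third} holds exactly on $\bigcap_NO_N$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Theorems \ref{th:main} and \ref{th:sharp} determine how large the zero set of the Lyapunov exponent can be when weak bonds occur with a prescribed power-law frequency. They also explain the exponent $1/2$ in Theorem \ref{th:BJK}: it comes from a simple zero of the off-diagonal term, and a double zero lowers it to $1/3$.

Two matters are not settled here. We have not shown that \eqref{eq:dim} is optimal in case (S), or among quasiperiodic operators with smooth coefficients. Nor does our method give the exact dimension of the spectrum in Theorem \ref{th:BJK} or Corollary \ref{coro:EHM}. For the almost Mathieu operator that dimension is zero at sufficiently well approximated frequencies \cite{LS2016,ALSZ2024}, so an exact answer has to involve the arithmetic of $\alpha$, which our argument does not use.

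\end{document}
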